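\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\MS}{\mathbb{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\td}[1]{\widetilde{#1}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\wt}{wt}

\theoremstyle{definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{rmk}[equation]{Remark}
\newtheorem*{thm*}{Theorem}
\numberwithin{equation}{subsection}

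\title[Displays and $K(n)$-local finiteness]{Displays, $p$-divisible groups, and finiteness in $K(n)$-local homotopy theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Morava stabilizer group has finite cohomology in each degree with coefficients in any module which extends from Lubin--Tate space to a coherent sheaf on the moduli stack of $p$-divisible groups in characteristic $p$. It follows, at all primes and heights, that the $K(n)$-local stable homotopy groups of every $\pi$-finite space are finitely generated, and that the $K(n)$-local unstable homotopy groups of spheres are finite. The number of generators grows at most polynomially with the degree. The proof degenerates the stack of displays to a gerbe over a proper stack.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

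Let $p$ be a prime and $n\ge 1$ a height. Write $E_n$ for Morava $E$-theory, $\MS_n$ for the Morava stabilizer group, and $\GG_n$ for its extension by the Galois group. The homotopy groups of a dualizable $K(n)$-local spectrum $X$ are computed by the descent spectral sequence \cite{DH,BH}
\begin{equation}\label{eq:descent}
H^s(\GG_n;(E_n)^\vee_tX)\Rightarrow\pi_{t-s}X .
\end{equation}
At height one the coefficients are finitely generated over $\ZZ_p$. For this reason $J$-theory gives finite answers, both for the sphere spectrum and for the unstable $v_1$-periodic homotopy groups of spheres \cite{Mah,Tho}.

For $n\ge2$ the coefficients are modules over a power series ring, and no finiteness is apparent. The resolution of Goerss, Henn, Mahowald, and Rezk \cite{GHMR} has terms of infinite rank. So does the $K(2)$-localization of Behrens's analog $Q(\ell)$ of the $J$-theory spectrum \cite{Beh}. The idea behind $Q(\ell)$, continued in \cite{BL}, is to replace the action of $\MS_n$ on Lubin--Tate space by something algebraic, namely a moduli stack of abelian varieties and isogenies. We follow the same idea, but use the moduli stack of $p$-divisible groups.

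Whether $\pi_tS_{K(n)}$ is finitely generated was for a long time an open question \cite{HS}. For $n=2$ and $p\ge5$ it follows from the calculation of Shimomura and Yabe \cite{SY}, and the rational homotopy groups were found in \cite{BSSW}. A recent preprint \cite{OAI} proves finite generation for $L_{K(n)}F$, for every finite spectrum $F$. The statement does not extend to all dualizable spectra: it already fails for some invertible $K(2)$-local spectra \cite[\S15]{HS}. In this paper we give a geometric condition which guarantees it, and verify this condition for spectra coming from higher semiadditivity and from unstable homotopy theory.

\subsection{Algebraic modules}

Fix a finite field $\FF$ containing $\FF_{p^h}$ for all $h\le n$. Let $G$ be the universal deformation, in characteristic $p$, of the Honda $p$-divisible group of height $n$ and dimension one. It is defined over
$$R=\FF[[u_1,\dots,u_{n-1}]].$$
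Let $\omega$ be its module of invariant differentials. Let $\cB$ be the moduli stack over $\FF$ of $p$-divisible groups of height $n$ and dimension one, and let $\cB_m$ be the stack of their truncations of level $m$.

The pullback to $R$ of a coherent sheaf on some $\cB_m$ is a finitely generated $R$-module with a continuous semilinear action of $\MS_n$. We call the modules which arise in this way \emph{algebraic}. Examples are the coordinate rings of $G[p^m]$, of the schemes of subgroups of $G$, and of the schemes of Drinfeld level structures on $G$.

\begin{thm*}[Theorem~\ref{thm:algebraic}]
Let $M$ be an algebraic module. For every $s$ the groups $H^s(\MS_n;M\otimes\omega^k)$ are finite, of dimension $O(1+|k|^{n-1})$.
\end{thm*}

There is no restriction on $p$ or $n$, here or below.

\subsection{Finiteness for spaces}

A space is \emph{$\pi$-finite} if it has finitely many components and finitely many nonzero homotopy groups, all of them finite. The $K(n)$-localizations of such spaces are dualizable \cite{HL}. We show that their Morava modules are algebraic modulo $p$.

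\begin{thm*}[Theorem~\ref{thm:pifinite}]
Let $T$ be a $\pi$-finite space. Then $\pi_tL_{K(n)}\Sigma^\infty_+T$ is a finitely generated $\ZZ_p$-module, with $O(1+|t|^{n-1})$ generators.
\end{thm*}

When $T$ is a point, finite generation is the theorem of \cite{OAI}. Our argument does not use that theorem, and gives another proof of it.

Let $\Phi_n$ be the Bousfield--Kuhn functor, which computes unstable $v_n$-periodic homotopy groups \cite{Kuhn}. We obtain a chromatic counterpart of Serre's finiteness theorem.

\begin{thm*}[Theorem~\ref{thm:spheres}]
For every sphere $S^m$ with $m\ge1$, the group $\pi_tL_{K(n)}\Phi_nS^m$ is finite, with $O(1+|t|^{n-1})$ generators.
\end{thm*}

These groups are the subject of work of Behrens and Rezk \cite{BR}, and Wang computed them for $S^3$ at height two \cite{Wang}.

\subsection{The degeneration}

A $p$-divisible group has a display, which is an invertible matrix of Witt vectors taken up to Frobenius-twisted conjugation. We filter the resulting groupoid so that the Frobenius-twisted half of the conjugation dominates. The stack $\cD$ of displays then degenerates to a gerbe over a stack $Z$ of dimension $n-1$. Up to a finite group scheme, the band of this gerbe is a product of $n^2$ copies of the Frobenius kernel of the Witt vectors, and the cohomology of this product is an exterior algebra. The stack $Z$ is proper, because Frobenius contracts a space of norms. Hence $\cD$ has finite cohomology, although it is not of finite type. The height $n$ point of $\cD$ is then isolated by induction on the height.

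\begin{rmk}
We draw on earlier work as follows.
\begin{itemize}
\item Lawson \cite{Law} introduced displays into homotopy theory and wrote down their Hopf algebroid. The comparison with $p$-divisible groups is due to Zink \cite{Zink} and Lau \cite{Lau}.
\item Our filtration is modeled on those of Lazard \cite{Laz} and Ravenel \cite[\S6.3]{Rav}. A degeneration of finite groups of Lie type to Frobenius kernels appears in work of Lin and Nakano \cite{LN}.
\item The convergence argument uses local cohomology along cells in the manner of Kempf \cite{Kem}. The space of norms is that of Goldman and Iwahori \cite{GI}.
\item The papers \cite{BSSW} and \cite{BMR} study the cohomology of $\GG_n$ by means of $p$-adic analytic geometry, which is not used here.
\end{itemize}
\end{rmk}

\begin{rmk}
We bound these groups but do not compute them, and we do not claim that the exponent $n-1$ is sharp. We also do not address the duality conjecture for $Q(\ell)$ made in \cite{Beh}.
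\end{rmk}

\subsection{Organization of the paper}

Section~\ref{sec:displays} describes $\cD$ and its height strata. The degeneration is constructed in Section~\ref{sec:degen}, and it is used in Section~\ref{sec:cohD} to bound the cohomology of $\cD$. In Section~\ref{sec:stab} we pass to the stabilizer group. Section~\ref{sec:htpy} contains the applications to homotopy groups.

\section{The stack of displays}\label{sec:displays}

For $n=1$ we have $R=\FF$ and $\MS_1=\ZZ_p^\times$, and Theorem~\ref{thm:algebraic} is clear. Until Section~\ref{sec:htpy} we assume that $n\ge2$ and that all rings are $\FF$-algebras. Our stacks are presented by flat groupoids of affine schemes. Their cohomology is that of the cobar complex, which is independent of the presentation by flat descent.

We say that the cohomology of a coefficient object $M$ is \emph{moderate} if, in each degree, the cohomology of $M\otimes\omega^k$ has finite dimension $O(1+|k|^{n-1})$. This property passes to extensions and cones. It also passes to $M$ from the terms of any right resolution of $M$.

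\subsection{Matrices}

Write a Witt vector as $x=\sum_jV^j[x_j]$, and call $x_j$ its component of \emph{level} $j$. The Frobenius $F$ raises each component to the $p$th power. We have $p=VF$ and
\begin{equation}\label{eq:product}
V^i[x]\cdot V^j[y]=V^{i+j}[x^{p^j}y^{p^i}].
\end{equation}
Divide $n\times n$ matrices into blocks of sizes $1$ and $n-1$. Let $H\subset GL_n(W)$ be the group scheme of matrices $\gamma$ as below, and define $\Phi(\gamma)$ by
$$\gamma=\begin{pmatrix}a&Vb\\c&d\end{pmatrix},\qquad
\Phi(\gamma)=\begin{pmatrix}Fa&b\\pFc&Fd\end{pmatrix}.$$
The stack $\cD$ of displays of height $n$ and dimension one is the quotient of $GL_n(W)$ by the action $\gamma\cdot g=\Phi(\gamma)g\gamma^{-1}$; see \cite[\S2]{Law}. Using Witt vectors of length $m$ for $g,a,b,c,d$ gives a smooth group $H_m$ and a smooth algebraic stack $\cD_m$, and $\cD=\lim\cD_m$.

Put $L=GL_1\times GL_{n-1}$. The homomorphism $H_m\to L$ sending $\gamma$ to $l=(a_0,d_0)$ has unipotent kernel. A finite dimensional representation $V$ of $L$ gives a vector bundle on $\cD$, also written $V$. On $\cB$ the two standard representations give $\Lie G=\omega^{-1}$ and $\omega_{G^\vee}$.

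\begin{thm}[Lau {\cite[Theorems A, B, C]{Lau}}]\label{thm:Lau}
There are compatible maps $\cB_m\to\cD_m$ with the following properties.
\begin{enumerate}
\item Each is smooth, an equivalence on geometric points, and a gerbe banded by a finite flat infinitesimal group scheme.
\item Over any ring, $\cB\to\cD$ is an equivalence on the objects whose geometric fibers have no multiplicative part.
\end{enumerate}
\end{thm}

Part (2) is Lau's Theorem C applied to the dual group. We also use Grothendieck's deformation theory \cite[Th\'eor\`eme 4.4]{Ill}. The maps $\cB_{m+1}\to\cB_m$ are smooth and surjective. The ring $R$ is a completed local ring of a smooth chart of $\cB_m$, and $\Spec R\to\cB_m$ is faithfully flat. The Kodaira--Spencer map identifies the module $\Omega$ of continuous differentials of $R$ with $\omega\otimes\omega_{G^\vee}$.

\subsection{The height strata}

Let $Y=GL_n$, so that $\cD_1=[Y/H_1]$. Write the last $n-1$ rows of $g\in Y$ as $(y,B)$, where $y$ is a column and $B$ is square. For $1\le h\le n$, let $Y^h\subset Y$ be the reduced locus on which the $p^{-1}$-linear operator $z\mapsto(Bz)^{1/p}$ has stable rank $n-h$. This is the locus where the formal group has height $h$. The union $Y^{\le h}$ of the first $h$ strata is open. Let $\cD^h$ and $\cD^{\le h}$ be the corresponding substacks of $\cD$.

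Let $Q\subset H_1$ be the subgroup $c_0=0$. Its elements are pairs $(l,b_0)$, and it acts on $Y$ by
\begin{equation}\label{eq:Qaction}
g\longmapsto M_0\,g\,l^{-1},\qquad M_0=\begin{pmatrix}a_0^p&b_0\\0&d_0^{(p)}\end{pmatrix}.
\end{equation}
Let $\sigma_h$ be the permutation matrix of the cycle $1\mapsto2\mapsto\dots\mapsto h\mapsto1$. Let $\Sigma_h\subset Y^h$ be the affine space of matrices obtained from $\sigma_h$ by placing arbitrary entries $x_\alpha$ in the positions $(\alpha,1)$ with $\alpha>h$.

\begin{lem}\label{lem:slice}
The scheme $Y^h$ is a single $H_1$-orbit, smooth of codimension $h-1$. The action map $Q\times\Sigma_h\to Y^h$ is faithfully flat.
\end{lem}

\begin{proof}
Consider a geometric point $g$ of $Y^h$. Its orbit under the subgroup $l=1$ is free, and is determined by $y$, $B$ and $\det g$. The element $l$ sends $(y,B)$ to $(d_0^{(p)}ya_0^{-1},d_0^{(p)}Bd_0^{-1})$.

The operator $z\mapsto(Bz)^{1/p}$ is the sum of a bijective part and a nilpotent part. The first has a basis of fixed vectors, unique up to $GL_{n-h}(\FF_p)$. Since $y$ generates the cokernel of $B$, the nilpotent component of $(y/a_0)^{1/p}$ is a cyclic vector for the second. So for each $a_0$, a nonempty finite set of matrices $d_0$ brings $(y,B)$ into the shape of a point of $\Sigma_h$. The resulting determinant is proportional to $a_0^{p-p^{1-h}}$, so it equals $\det\sigma_h$ for a nonempty finite set of values of $a_0$. Thus the action map is surjective and quasi-finite.

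The entries $x_\alpha$ can be removed using $c_0$, so $Y^h$ is one $H_1$-orbit and is smooth. Its dimension is $\dim Q+n-h=n^2-h+1$. A quasi-finite map between smooth varieties of equal dimension is flat.
\end{proof}

\subsection{A small atlas}

Write $[g]$ for the entrywise Teichm\"uller lift of $g\in Y$.

\begin{lem}\label{lem:atlas}
The map $Y\to\cD$, $g\mapsto[g]$, is faithfully flat. The stack $\cD^h$ is the classifying stack of the automorphism group scheme of $[\sigma_h]$.
\end{lem}

\begin{proof}
A filtered colimit of faithfully flat algebras is faithfully flat, so we may work with $\cD_m$. Over an algebraically closed field, a one dimensional $p$-divisible group of height $n$ is determined by $h$. Thus the $[\sigma_h]$ represent all geometric points of $\cD_m$. Each stratum of $\cD_m$ is reduced and has one point, so the map to it given by $[\sigma_h]$ is faithfully flat. This gives the second assertion.

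It remains to see that $H_m\times Y\to GL_n(W_m)$ is smooth; compare \cite[\S4]{Law}. Varying $g$ accounts for the tangent directions of level $0$. An infinitesimal $\gamma=1+\eta$ has $F\eta=0$, so it changes $[g]$ by
$$\begin{pmatrix}0&b\\0&0\end{pmatrix}[g]-[g]\eta .$$
In level $j\ge1$ this is $-g^{(p^j)}\eta_j$ plus a term in $b_j$. Here $\eta_j$ is arbitrary, and $b_j$ occurs only in $\eta_{j+1}$. Descending induction on $j$ shows that all tangent directions of positive level are attained.
\end{proof}

\section{A degeneration of the stack of displays}\label{sec:degen}

\subsection{The filtration}

By Lemma~\ref{lem:atlas}, $\cD$ is presented by a Hopf algebroid $(A,\Gamma)$ with $A=\cO(Y)$. An arrow from $g$ to $g'$ is an element $\gamma\in H$ with
$$\Phi(\gamma)=M,\qquad M:=[g']\,\gamma\,[g]^{-1}.$$
In level $0$ this equation says that
\begin{equation}\label{eq:level0}
g'=M_0\,g\,\gamma_0^{-1},
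\end{equation}
which we regard as the definition of $g'$. Introduce the extra variable $e=Fc$. Then $\Gamma$ is generated over $A\otimes\cO(Q)$ by the entries of $a_j,b_j,d_j$ for $j\ge1$ and of $c_j,e_j$ for $j\ge0$. The relations, read entrywise, are
\begin{equation}\label{eq:relations}
\begin{gathered}
a_j^p=M_{11,j},\quad b_j=M_{12,j},\quad e_{j-1}^p=M_{21,j},\quad d_j^p=M_{22,j}\qquad(j\ge1),\\
c_j^p=e_j\qquad(j\ge0).
\end{gathered}
\end{equation}

We assign degrees as follows. The entries in the first column of $g$ have degree $5/4$, and its other entries have degree $0$. This grades $A$. Let $\epsilon_{\alpha\beta}$ be $1$ on the lower left block, $-1$ on the upper right block, and $0$ on the diagonal blocks. Put
$$\phi(j)=\min(j,28),\qquad\phi'(j)=\min(j,21),$$
$$\deg\gamma_{\alpha\beta,j}=p^j\bigl(\phi(j)+\epsilon_{\alpha\beta}\bigr),\qquad\deg e_j=p^{j+1}\bigl(\phi'(j)+1\bigr).$$
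The variable $b_j$ occurs in level $j+1$ of $\gamma$. In particular $l$ and $b_0$ have degree $0$, and $c_0$ has degree $1$. We give $\Gamma$ the increasing filtration by the images of the polynomials of bounded degree.

Let $f$ be a nondecreasing function. Call a Witt vector $x$ \emph{$f$-bounded} if $\deg x_j\le p^jf(j)$ for all $j$. The Witt polynomials are homogeneous when $x_j$ is given weight $p^j$. Therefore:
\begin{itemize}
\item sums of $f$-bounded vectors are $f$-bounded;
\item a summand for which all the inequalities are strict does not affect the symbols in degree $p^jf(j)$;
\item if $r$ is constant, the product of an $f$-bounded vector and an $r$-bounded vector is $(f+r)$-bounded.
\end{itemize}

Since $\deg c_0<5/4$, the entries of $g'$ obey the same bounds as those of $g$, and the symbol of $g'$ is $M_0gl^{-1}$. The first row of $[g]^{-1}$ is $(-5/4)$-bounded and its other rows are $0$-bounded. It follows that
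\begin{equation}\label{eq:Mbound}
\deg M_{\alpha\beta,j}\le p^j\bigl(\phi(j)+\tfrac14\bigr).
\end{equation}

\begin{lem}\label{lem:gr}
The ring $\gr\Gamma$ is generated over $A\otimes\cO(Q)$ by the same variables, subject to the relations
$$a_j^p=d_j^p=b_j=0\quad(j\ge1),\qquad e_j^p=0,\qquad c_j^p=\begin{cases}e_j&j\le21,\\0&j>21.\end{cases}$$
\end{lem}

\begin{proof}
The left sides of the first four relations in \eqref{eq:relations} have degree $p^{j+1}$ times $\phi(j)$, $\phi(j+1)-1$, $\phi'(j-1)+1$ and $\phi(j)$ respectively. For $j\ge1$ each of these degrees exceeds the bound \eqref{eq:Mbound}. Comparing $\deg c_j^p$ with $\deg e_j$, we see that the displayed relations are the leading forms of \eqref{eq:relations}.

These leading forms are a regular sequence. Homogenize the relations with a new variable $\tau$. Then $\tau$, together with any finite set of the homogenized relations, has no higher Koszul homology. So $\tau$ is a nonzerodivisor on the quotient by the homogenized relations. That quotient is therefore the Rees algebra of $\Gamma$, and its reduction modulo $\tau$ is $\gr\Gamma$.
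\end{proof}

\subsection{Composition}

Compatibility with composition is not formal, because $\phi$ is eventually constant. It holds because the relations lower the degree of $p$th powers. For a component $x=\gamma_{\alpha\beta,i}$ put
$$\wt(x^{p^r})=p^{-i-r}\deg(x^{p^r})-\epsilon_{\alpha\beta},$$
where the degree is taken in $\Gamma$.

\begin{lem}\label{lem:gain}
We always have $\wt(x^{p^r})\le\phi(i)$. Moreover, $\wt(x^{p^r})$ is at most $21$ if $r\ge1$, at most $16$ if $r\ge2$, and at most $10$ if $r\ge4$. If $x$ is not a component of $c$, the bound $16$ holds for $r\ge1$.
\end{lem}

\begin{proof}
The weight does not increase with $r$, which gives the first claim. The entries of $l$ and $b_0$ have weight $0$. For the other components use
$$a_i^p=M_{11,i},\quad d_i^p=M_{22,i},\quad b_{i-1}=M_{12,i-1},\quad c_i^{p^2}=M_{21,i+1}.$$
By \eqref{eq:Mbound}, these four elements have weight at most $29/p+1<16$. Also $c_i^p=e_i$ has weight at most $21$.

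Now apply $F^2$ to the definition of $M$ and use the bound $16$ for $F^2\gamma$. This gives $\deg(M_{\alpha\beta,j}^{p^2})\le17p^{j+2}$. So the $p^2$th powers of the four elements above have weight at most $17/p+1<10$.
\end{proof}

\begin{prop}\label{prop:coproduct}
The coproduct of $\Gamma$ preserves the filtration. In $\gr\Gamma$, the coproduct of a variable of level $j$ is a polynomial in variables of level at most $j$.
\end{prop}

\begin{proof}
By \eqref{eq:product}, an entry of a composite $\gamma''=\gamma\gamma'$ is a sum of terms
$$V^{i+j}[x^{p^j}y^{p^i}],\qquad x=\gamma_{\alpha\beta,i},\quad y=\gamma'_{\beta\delta,j}.$$
Since $\epsilon_{\alpha\beta}+\epsilon_{\beta\delta}=\epsilon_{\alpha\delta}$, we must show that
$$\wt(x^{p^j})+\wt(y^{p^i})\le\phi(i+j).$$
If $ij=0$ or $i+j\le28$, this follows from $\phi(i)+\phi(j)=\phi(i+j)$. In all other cases the inequality is strict. Indeed, by Lemma~\ref{lem:gain} the left side is at most $10+10$ if $i,j\ge4$, and at most $3+21$ if one of $i,j$ lies between $1$ and $3$.

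For $e''=Fc''$ we must show that
$$\wt(x^{p^{j+1}})+\wt(y^{p^{i+1}})\le\phi'(i+j).$$
This is clear if $i+j\le21$, so suppose that $i+j>21$. If $ij=0$, the left side is at most $21$. It is smaller unless the factor of positive level is a component of $c$, in which case its $p$th power is a component of $e$. If $ij\ne0$, the inequality is strict: the left side is at most $10+10$ if $i,j\ge3$, and at most $2+16$ otherwise.

The terms for which the inequality is strict do not contribute to the symbols. The other terms are monomials in variables of level at most $i+j$, which gives the second assertion.
\end{proof}

\subsection{The Rees groupoid}

The symbols of $l$ and $b_0$ define a faithfully flat map from $\Spec\gr\Gamma$ to the action groupoid $Q\times Y$ of \eqref{eq:Qaction}. It is compatible with sources, targets and composition. Let $\cK$ be its kernel, a monoid scheme over $Y$.

\begin{lem}\label{lem:kernel}
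The scheme $\cK$ is a flat group scheme over $Y$. It has a normal subgroup isomorphic to $W[F]^{n^2}$ with finite flat quotient. Consequently each $H^s(\cK;\cO_Y)$ is a finitely generated $A$-module.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:gr} and Proposition~\ref{prop:coproduct}, the variables of level at most $j$ generate a finite free sub-bialgebra of $\cO(\cK)$ with nilpotent augmentation ideal. Such a bialgebra is a Hopf algebra by Nakayama's lemma. Hence $\cK$ is a group.

Let $\cK'$ be the kernel of the quotient defined by the variables of level at most $28$. In the proof of Proposition~\ref{prop:coproduct}, only the terms with $ij=0$ survive on $\cK'$. So the group law of $\cK'$ is Witt vector addition in the entries of $a,d,c,e$. There are $1+(n-1)^2+2(n-1)=n^2$ entries, and all components have vanishing $p$th power. Thus $\cK'\cong W[F]^{n^2}$.

The group $W[F]$ is Cartier dual to the formal additive group, so its cohomology is exterior on one generator. The last assertion follows from the Hochschild--Serre spectral sequence.
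\end{proof}

Let $\td\Gamma$ be the Rees algebra of $\Gamma$. We take the Rees variable $\tau$ to have degree $1/N$, with $N$ divisible enough that all degrees in this paper lie in $\frac1N\ZZ$. The Rees algebra of $A$ is $A[\tau]$.

We use the following standard criterion: if $\tau$ is a nonzerodivisor on a ring and on a module over it, and the module is faithfully flat both modulo $\tau$ and after inverting $\tau$, then it is faithfully flat. By Lemmas~\ref{lem:atlas} and~\ref{lem:gr}, $\td\Gamma$ is faithfully flat over $A[\tau]$ through the source map. By Proposition~\ref{prop:coproduct}, the pair $(A[\tau],\td\Gamma)$ is a category scheme.

It is a groupoid. To see this, consider the shearing map $(\gamma,\gamma')\mapsto(\gamma\gamma',\gamma')$. It is an isomorphism after inverting $\tau$, and also modulo $\tau$ by Lemma~\ref{lem:kernel}. The rings involved have no $\tau$-torsion, so it is an isomorphism.

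Let $\cX\to\mathbb{A}^1$ be the resulting stack, with the $\GG_m$-action given by the grading. Its fiber at $\tau=1$ is $\cD$. Its fiber $\cX_0$ at $\tau=0$ is a gerbe, banded by $\cK$, over
$$Z=[Y/Q].$$
Representations of $L$ define graded vector bundles on $\cX$, since $l$ has degree $0$.

\section{The cohomology of the stack of displays}\label{sec:cohD}

\subsection{The special fiber}

\begin{prop}\label{prop:proper}
The algebraic stack $Z$ is proper of dimension $n-1$, with finite diagonal.
\end{prop}

\begin{proof}
A point of $Z$ consists of vector bundles $\Lambda_1,\Lambda_2$ of ranks $1$ and $n-1$ and an exact sequence
\begin{equation}\label{eq:Zpoint}
0\to\Lambda_1^{(p)}\to\Lambda_1\oplus\Lambda_2\to\Lambda_2^{(p)}\to0 .
\end{equation}
The stack is of finite type with affine diagonal. Let $K$ be an algebraically closed, spherically complete valued field with value group $\mathbb{R}$. Every discrete valuation ring is dominated by the valuation ring of such a field. By the valuative criteria, it suffices to show that $Z(\cO_K)\to Z(K)$ is an equivalence.

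Fix a $K$-point. Lattices in a finite dimensional $K$-vector space correspond to norms. The norms form a complete metric space under
$$\operatorname{dist}(\|\cdot\|,\|\cdot\|')=\sup_{z\ne0}\bigl|\log\|z\|-\log\|z\|'\bigr|.$$
Given norms on $\Lambda_1$ and $\Lambda_2$, give their sum the maximum norm. Through \eqref{eq:Zpoint} this induces a subspace norm on $\Lambda_1^{(p)}$ and a quotient norm on $\Lambda_2^{(p)}$. Undoing the Frobenius twist gives new norms on $\Lambda_1$ and $\Lambda_2$.

The first two steps do not increase distances, and the last divides them by $p$. So there is a unique fixed pair of norms. The fixed pairs are exactly the pairs of lattices for which \eqref{eq:Zpoint} is exact over $\cO_K$.
\end{proof}

\begin{cor}\label{cor:special}
For every representation $V$ of $L$, the cohomology $H^*(\cX_0;V)$ is moderate.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:kernel}, the higher direct images of the structure sheaf under $\cX_0\to Z$ are coherent. So it suffices to treat a coherent sheaf on $Z$.

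Let $\bar Z$ be the coarse space \cite{KM}, a proper algebraic space of dimension $n-1$. Higher direct images under $Z\to\bar Z$ preserve coherence \cite{Ols}. \'Etale locally on $\bar Z$, the stack $Z$ has a finite flat cover on which $\omega$ is trivial, and the norm of a generator trivializes a power of $\omega$ on $Z$. Hence some power of $\omega$ descends to $\bar Z$. On $\bar Z$, the cohomology of a coherent sheaf twisted by the $k$th power of a line bundle has dimension $O(1+|k|^{n-1})$.
\end{proof}

\subsection{Convergence}

The filtration of $\Gamma$ is not bounded below, so Corollary~\ref{cor:special} does not yet say anything about $\cD$. The following proposition supplies the missing bound.

\begin{prop}\label{prop:bounded}
For every $V$ and $s$, the grading on the $\FF[\tau]$-module $H^s(\cX;V)$ is bounded below.
\end{prop}

\begin{proof}
In the Rees groupoid, \eqref{eq:level0} becomes
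\begin{equation}\label{eq:level0rees}
M_0\,g=g'\begin{pmatrix}a_0&0\\\tau^{N/4}c_0&d_0\end{pmatrix}.
\end{equation}
So the strata $Y^h\times\mathbb{A}^1$ are invariant, and it suffices to treat local cohomology along each of them. Let $\mathcal{N}$ be the normal bundle of $Y^h$. The local cohomology sheaf lies in degree $h-1$. It has an exhaustive increasing filtration with quotients
\begin{equation}\label{eq:pieces}
V\otimes(\Sym^i\mathcal{N}^*)^*\otimes\det\mathcal{N},\qquad i\ge0 .
\end{equation}
We will bound the grading on the cohomology of these bundles from below, uniformly in $i$.

\medskip\noindent\emph{Restriction to the slice.}
The map from $\Sigma_h\times\mathbb{A}^1$ to the stratum of $\cX$ is faithfully flat. This follows from the flatness criterion: at $\tau=0$ use Lemma~\ref{lem:slice}, and away from $\tau=0$ use the second assertion of Lemma~\ref{lem:atlas}. We may therefore use the cobar complex of the restriction $\td\Gamma_h$ of $\td\Gamma$ to this slice. Write $x_\alpha$ and $x'_\alpha$ for the coordinates of the source and the target.

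\medskip\noindent\emph{A change of grading.}
Put
$$\nu_1=\frac{5}{4(p^h-1)},\qquad\nu_\alpha=p^{h+1-\alpha}\nu_1\quad(2\le\alpha\le h),\qquad\nu_\alpha=0\quad(\alpha>h).$$
Then $0\le\nu_\alpha<1$ for $\alpha\ge2$. The diagonal torus acts on the groupoid by conjugation with the arrows given by its Teichm\"uller lifts. We modify the $\GG_m$-action by the cocharacter $-\nu$ of this torus. The modification is inner, so it does not change the grading on cohomology, provided we also regrade $V$ by $\nu$. The new degrees are
$$\deg'g_{\alpha\beta}=\deg g_{\alpha\beta}+\nu_\beta-p\nu_\alpha,\qquad
\deg'\gamma_{\alpha\beta,j}=\deg\gamma_{\alpha\beta,j}+p^j(\nu_\beta-\nu_\alpha),$$
and $e_j$ is shifted in the same way as $c_j^p$. The positions of the nonzero entries of $\sigma_h$ now have degree $0$. So $\Sigma_h$ is stable, and $\deg'x_\alpha=5/4+\nu_1>0$.

\medskip\noindent\emph{The groupoid is bounded below.}
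Let $C\subset\td\Gamma_h$ be the subring generated by $\tau$, the $x_\alpha$ and $x'_\alpha$, the $a_j$ and $d_j$ with $j\ge1$, and all $c_j$ and $e_j$. These generators have positive degree.

On $\Sigma_h$ the determinant is constant, so $g^{-1}$ has entries in $C$. By \eqref{eq:level0rees}, the $p$th power of each entry of $l$ is a $C$-linear combination of $1$ and the entries of $l$. Thus $C[l]$ is a finite $C$-module. The same equation shows that $b_0$ has entries in $C[l]$ and that $(\det l)^{p-1}=1$. The relations $b_j=M_{12,j}$ then put every $b_j$ in $C[l]$, by induction on $j$. Hence $\td\Gamma_h=C[l]$ is bounded below, and so is each of its tensor powers.

\medskip\noindent\emph{The normal bundle is positive.}
If $h=1$ then $\mathcal{N}=0$. Let $h\ge2$. The stratum $Y^h$ is defined by a condition on the block $B$. At $\sigma_h$, the infinitesimal action of $GL_{n-1}$ changes $B$ by $-B\xi$, with $\xi$ arbitrary. These changes fill out all the rows of $B$ except the one with index $2$. So the fiber of $\mathcal{N}$ at $\sigma_h$ is spanned by the vectors $\partial/\partial g_{2\beta}$ with $\beta\ge2$. Their degrees $p\nu_2-\nu_\beta$ are positive. As $\Sigma_h$ is a positively graded affine space with origin $\sigma_h$, the restriction of $\mathcal{N}$ to it is generated in positive degrees.

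It follows that the modules \eqref{eq:pieces} have a lower bound on $\Sigma_h$ which is independent of $i$. The same is then true of each term of their cobar complexes.
\end{proof}

\begin{thm}\label{thm:cohD}
For every representation $V$ of $L$, the cohomology $H^*(\cD;V)$ is moderate.
\end{thm}

\begin{proof}
The cobar complex of $\cX$ has no $\tau$-torsion, so $H^s(\cX;V)/\tau$ embeds in $H^s(\cX_0;V)$. By Proposition~\ref{prop:bounded} and the graded Nakayama lemma, $H^s(\cX;V)$ is generated over $\FF[\tau]$ by at most $\dim H^s(\cX_0;V)$ elements. Setting $\tau=1$ gives
$$\dim H^s(\cD;V)\le\dim H^s(\cX_0;V).$$
Apply this to $V\otimes\omega^k$ and use Corollary~\ref{cor:special}.
\end{proof}

\section{The cohomology of the Morava stabilizer group}\label{sec:stab}

We identify a sheaf on $\cD_m$ with the $\MS_n$-module obtained by pulling it back to $R$. Let $\fm$ be the maximal ideal of $R$, and put $\cH=H^{n-1}_\fm(R)$. A subscript $h$ on $R$, $G$, $L$ or $\cH$ indicates the same object at height $h$.

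\subsection{Local cohomology}

\begin{prop}\label{prop:local}
For every vector bundle $M$ on $\cD_m$, the cohomology $H^*(\MS_n;M\otimes\cH)$ is moderate.
\end{prop}

\begin{proof}
The stack $\cD_m$ is the quotient of an affine scheme by $H_m$. So $M$ has a right resolution by bundles associated to representations of $H_m$. These have finite filtrations whose quotients are representations of $L$. We may thus assume that $M=V$ is a representation of $L$.

We use induction on $n$. The complex $R\Gamma(\cD;V)$ has a finite filtration with quotients
$$C_h=R\Gamma_{\cD^h}(\cD^{\le h};V),\qquad1\le h\le n.$$
We will show that $C_n=R\Gamma(\MS_n;V\otimes\cH)[1-n]$ and that $C_h$ is moderate for $h<n$. The proposition then follows from Theorem~\ref{thm:cohD}.

For $h=1$, an automorphism of $[\sigma_1]=1$ satisfies $Fa=a$, $Fd=d$, $b=Vb$ and $c=pFc$. The last two equations force $b=c=0$. So $\cD^1$ is the classifying stack of $\ZZ_p^\times\times GL_{n-1}(\ZZ_p)$. The cohomology of this group with finite coefficients is finite in each degree \cite{Laz}, and $\omega$ is a character of finite order. Thus $C_1$ is moderate.

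Let $h\ge2$. By Theorem~\ref{thm:Lau}(2), the infinitesimal neighborhoods of the stratum are the same in $\cD$ and in $\cB$. Both stacks are flat over $\cD_1$, so we may compute $C_h$ on $\cB$. On these neighborhoods the $p$-divisible group is an extension of an \'etale group of height $n-h$ by a formal group of height $h$. By Lubin--Tate theory the formal group is classified by $[\Spf R_h/\MS_h]$. The extension splits after a faithfully flat base change. So the formal neighborhood of the stratum is the classifying stack, over $[\Spf R_h/\MS_h]$, of the group
$$\mathcal{A}=(T_pG_h)^{n-h}\rtimes GL_{n-h}(\ZZ_p).$$
The stratum is cut out by $v_1,\dots,v_{h-1}$, and therefore
$$C_h=R\Gamma\bigl(\MS_h;R\Gamma(\mathcal{A};V\otimes\cH_h)\bigr)[1-h].$$
For $h=n$ this is the formula claimed above.

Suppose that $h<n$. The connected-\'etale sequence reduces the structure group $L$ to a parabolic subgroup with Levi factor $L_h\times GL_{n-h}$. So $V$ has a finite filtration whose quotients are tensor products of a representation of $L_h$ and a representation of $GL_{n-h}(\FF_p)$. The group $(T_pG_h)^{n-h}$ acts trivially on these quotients.

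The Cartier dual of $T_pG_h$ is $G_h^\vee$, which is a formal Lie group because $h\ge2$. By the Koszul complex, the cohomology of $(T_pG_h)^{n-h}$ is the exterior algebra on $\Lie(G_h^\vee)\otimes\FF_p^{n-h}$. This algebra has a filtration of the same kind as $V$. Finally, $GL_{n-h}(\ZZ_p)$ has finite cohomology in each degree.

Hence, in each degree, $C_h$ is bounded by finitely many groups $H^*(\MS_h;V'\otimes\cH_h)$, with $V'$ a representation of $L_h$. Twisting $V$ by $\omega^k$ twists each $V'$ by $\omega^k$. By induction $C_h$ is moderate.
\end{proof}

\subsection{Duality}

Some care is needed in dualizing, because $\MS_n$ may contain elements of order $p$.

\begin{prop}\label{prop:formal}
For every coherent sheaf $M$ on $\cD_m$, the cohomology $H^*(\MS_n;M)$ is moderate.
\end{prop}

\begin{proof}
Since $\cD_m$ is a smooth quotient of an affine scheme, $M$ has a finite left resolution by vector bundles. So we may assume that $M$ is a vector bundle.

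Increase $m$ until the kernel $U$ of $\MS_n\to H_m(\FF)$ is a torsion-free pro-$p$ group. Then $U$ satisfies Poincar\'e duality in dimension $n^2$ \cite{Laz}. The group $\MS_n$ preserves the orientation, because its adjoint representation has determinant one. Put $\Delta=\MS_n/U$.

Embed $H_m$ in some $GL_r$. Let $P$ be the bundle on $\cD_m$ associated to the Steinberg representation of $GL_r$ for the field $\FF$. That representation is projective over $GL_r(\FF)$, so $P/\fm P$ is a projective $\FF[\Delta]$-module.

For a finite $\FF[\MS_n]$-module $J$ with dual $J^\vee$, the norm map and duality for $U$ give natural maps
$$R\Gamma(\MS_n;J)=R\Gamma(U;J)^{h\Delta}\longleftarrow R\Gamma(U;J)_{h\Delta}\simeq R\Gamma(\MS_n;J^\vee)^\vee[-n^2].$$
The norm map is an equivalence if $J$ is a projective $\FF[\Delta]$-module, and hence if $J$ is an iterated extension of such modules. Since $U$ acts trivially on simple modules, this applies to $J=(M\otimes P)/\fm^i$.

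Pass to the limit over $i$. By local duality, the continuous dual of $M\otimes P$ is $(M\otimes P)^*\otimes\det\Omega\otimes\cH$. We obtain
$$H^s(\MS_n;M\otimes P)\cong H^{n^2-s}\bigl(\MS_n;(M\otimes P)^*\otimes\det\Omega\otimes\cH\bigr)^\vee .$$
The line bundle $\det\Omega$ comes from a character of $L$. By Proposition~\ref{prop:local}, $M\otimes P$ has moderate cohomology for every vector bundle $M$.

The map $M\to M\otimes P^*\otimes P$ is injective with locally free cokernel. Iterating it gives a right resolution of $M$ by bundles with moderate cohomology.
\end{proof}

\subsection{Frobenius descent}

A sheaf such as $\cO(G[p])$ need not come from the stack of displays. However, a sufficiently high Frobenius twist of it does.

\begin{thm}\label{thm:algebraic}
For every algebraic module $M$, the cohomology $H^*(\MS_n;M)$ is moderate.
\end{thm}

\begin{proof}
Suppose that $M$ comes from $\cB_m$. Let $q$ be a large power of $|\FF|$, and let $f$ be the $q$th power Frobenius. It kills the band of the gerbe $\cB_m\to\cD_m$ of Theorem~\ref{thm:Lau}(1). So the band acts trivially on $f^*M$, and $f^*M$ descends to a coherent sheaf on $\cD_m$.

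Let $R'$ denote $R$, regarded as an $R$-algebra through $f$. It is finite and faithfully flat, so $M\otimes\omega^k$ has an equivariant right resolution by the modules
$$M\otimes\omega^k\otimes(R')^{\otimes(i+1)}\cong f^*M\otimes\omega^{qk}\otimes(f^*R')^{\otimes i},\qquad i\ge0.$$
Filter $f^*R'=R\otimes_{R^q}R$ by powers of the ideal of the diagonal. The quotients are the homogeneous parts of $\Sym(\Omega)$ modulo the $q$th powers of the elements of $\Omega$. These come from representations of $L$. Proposition~\ref{prop:formal} therefore applies to every term of the resolution.
\end{proof}

\section{Homotopy groups}\label{sec:htpy}

Let $E$ be the Morava $E$-theory with $E_0/p=R$. It carries the Quillen $p$-divisible group $\bG$, which is oriented in the sense of Lurie \cite{L2}. In this section we regard $\cB$ and $\cB_m$ as stacks over $\FF_p$.

\subsection{Descent data}

Let $\mathcal{C}$ be the $\infty$-category of pairs $(B,\bG_B)$ of the following kind. The first entry is a $p$-complete, even, weakly periodic $E_\infty$-ring with $\pi_0B$ torsion-free. The second is an oriented $p$-divisible group of height $n$ over $B$.

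\begin{lem}\label{lem:coproducts}
Every object $(B,\bG_B)$ of $\mathcal{C}$ has a coproduct $B\sqcup E$ with $(E,\bG)$, and
$$\Spec\bigl(\pi_0(B\sqcup E)/p\bigr)=\Spec(\pi_0B/p)\times_\cB\Spec R .$$
\end{lem}

\begin{proof}
Put $S=\pi_0B/p$ and let $\Spec D$ be the fiber product on the right. We first show that $D$ is flat and relatively perfect over $S$.

We have $D=\operatorname{colim}D_m$, where $D_m$ is defined using $\cB_m$. Each $D_m$ is faithfully flat over $S$. It is also flat and relatively perfect over a smooth $S$-algebra, because $R$ is a completed local ring of a smooth chart of $\cB_m$.

An $S$-derivation of $D_{m+1}$ vanishes on $R$, because the Kodaira--Spencer map is an isomorphism. It thus amounts to an infinitesimal automorphism of a truncated group of level $m+1$. Such an automorphism is trivial in level $m$ \cite[Th\'eor\`eme 4.4]{Ill}. So $D_m\to D_{m+1}$ kills relative differentials, and by Cartier's theorem it factors through the relative Frobenius of $D_{m+1}$. In the colimit, the relative Frobenius is an isomorphism.

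The ring $S$ is a perfect $\tau_{\ge0}B$-module, by periodicity. By \cite[Theorem 5.2.5]{L2}, $D$ lifts to a $p$-complete $\tau_{\ge0}B$-algebra $B'$ with $B'\otimes_{\tau_{\ge0}B}S=D$. Maps from $B'$ to a $p$-complete algebra $C$ are the same as $S$-algebra maps $D\to\pi_0C/p$.

On the other hand, $E$ is the oriented deformation ring of $G$ over $R$ \cite[Theorems 3.4.1 and 6.0.3]{L2}. So maps $(E,\bG)\to(C,\bG_C)$ are also the same as $S$-algebra maps $D\to\pi_0C/p$. Hence the $p$-completion of $B\otimes_{\tau_{\ge0}B}B'$ is the coproduct. It lies in $\mathcal{C}$ because $D$ is flat over $S$.
\end{proof}

\begin{prop}\label{prop:tempered}
Let $T$ be a $\pi$-finite space. The kernel and the cokernel of multiplication by $p$ on $\pi_tE^T$ are algebraic modules.
\end{prop}

\begin{proof}
Lurie's tempered cohomology \cite{L3} gives a $B$-algebra $B_\bG^T$ which is functorial on $\mathcal{C}$. For $B=E$ it is $E^T$ \cite[Theorem 4.2.5]{L3}. As $T$ is $\pi$-finite, its formation commutes with arbitrary base change \cite[Theorem 4.7.1]{L3}. The modules $\pi_tE^T$ are finitely generated, since $L_{K(n)}\Sigma^\infty_+T$ is dualizable \cite{HL}.

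Consider the cosimplicial object $E^{\sqcup(\bullet+1)}$ of $\mathcal{C}$. By Lemma~\ref{lem:coproducts}, on $\pi_0/p$ it is the \v{C}ech nerve of $\Spec R\to\cB$. Its terms are flat over each copy of $E$, because they are $p$-complete, torsion-free and flat modulo $p$, and $E_0$ is Noetherian.

Evaluating $B\mapsto B_\bG^T$ therefore equips the kernel and the cokernel with descent data for $\Spec R\to\cB$. By naturality, these data induce the usual action of $\MS_n$. The two modules are finitely presented, and $\cB=\lim\cB_m$. So the descent data are defined over some $\cB_m$.
\end{proof}

\subsection{$\pi$-finite spaces}

Say that a $K(n)$-local spectrum $X$ has \emph{polynomial type} if $\pi_t(X/p)$ is finite, of length $O(1+|t|^{n-1})$. These spectra form a thick subcategory. Since $X$ is $p$-complete, the condition implies that $\pi_tX$ is a finitely generated $\ZZ_p$-module with $O(1+|t|^{n-1})$ generators.

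\begin{prop}\label{prop:criterion}
Let $X$ be a dualizable $K(n)$-local spectrum. Suppose that the kernel and the cokernel of $p$ on $E^\vee_tX$ are algebraic for $t=0,1$. Then $X$ has polynomial type.
\end{prop}

\begin{proof}
Consider the spectral sequence \eqref{eq:descent} for $X/p$, formed with $E$. The module $E^\vee_t(X/p)$ is an extension of two algebraic modules, and
$$E^\vee_{t+2k}(X/p)=E^\vee_t(X/p)\otimes\omega^k .$$
By Theorem~\ref{thm:algebraic} and Galois descent, $E_2^{s,t}$ has length $O(1+|t|^{n-1})$ for each $s$. By the theorem of Hopkins and Ravenel, the spectral sequence has a horizontal vanishing line at a finite page; see \cite[\S10]{Mat}. So only finitely many values of $s$ contribute.
\end{proof}

\begin{thm}\label{thm:pifinite}
For every $\pi$-finite space $T$, the spectrum $L_{K(n)}\Sigma^\infty_+T$ has polynomial type.
\end{thm}

\begin{proof}
By ambidexterity \cite{HL}, this spectrum is equivalent to its dual $S_{K(n)}^T$. The Morava module of the dual is $\pi_*E^T$. Apply Propositions~\ref{prop:tempered} and~\ref{prop:criterion}.
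\end{proof}

\subsection{Unstable homotopy groups of spheres}

\begin{thm}\label{thm:spheres}
For $m\ge1$, the spectrum $L_{K(n)}\Phi_nS^m$ has polynomial type, and its homotopy groups are finite.
\end{thm}

\begin{proof}
The case $m=1$ is trivial. Arone and Mahowald \cite{AM} showed that the Goodwillie tower of a sphere converges in $v_n$-periodic homotopy, and that only finitely many layers contribute; see also \cite{BR}. So $L_{K(n)}\Phi_nS^m$ is built from finitely many spectra
$$L_{K(n)}(\partial_r\wedge S^{mr})_{h\Sigma_r},$$
where $\partial_r$ is the dual of the $r$th partition complex. The $\Sigma_r$-spectrum $\partial_r\wedge S^{mr}$ is built from finitely many shifts of orbits $(\Sigma_r/K)_+$. The homotopy orbit spectrum of $(\Sigma_r/K)_+$ is $\Sigma^\infty_+BK$. By Theorem~\ref{thm:pifinite}, each layer has polynomial type, and hence so does $L_{K(n)}\Phi_nS^m$.

If $m$ is odd, some $p^r$th power map is null on an iterated loop space of a connected cover of $S^m$, localized at $p$ \cite{Jam,CMN,Nei}. So $p^r$ annihilates $\Phi_nS^m$ and its $K(n)$-localization. If $m$ is even, a power of $p$ does so as well, by the fiber sequence
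$$S^{m-1}\to\Omega S^m\to\Omega S^{2m-1}.$$
A finitely generated $\ZZ_p$-module killed by a power of $p$ is finite.
\end{proof}

\end{document}
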